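\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Char}{\mathbf{1}}
\newcommand{\boldDelta}{\mathbf{\Delta}}
\newcommand{\boldSigma}{\mathbf{\Sigma}}
\newcommand{\mink}{\overline{\dim}_{\textnormal{box}}}
\DeclareMathOperator{\dv}{div}

\title{Circle Squaring without Toast}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short, self-contained proof of a theorem of Unger, Varadarajan and Weilacher: two bounded subsets of $\R^k$ with equal positive measure and small boundaries admit a translation equidecomposition in which each piece is a countable union of Boolean combinations of open sets and translates of the two sets. The translations are explicit, and we use no discrepancy inequality, toast, or integral flow theorem. For a disk and a square our pieces are finite Boolean combinations of open sets, which answers a question of the same authors.
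\end{abstract}

\maketitle

\section{Introduction}

\subsection{Circle squaring}

Sets $A,B\subseteq\R^k$ are \emph{equidecomposable by translations} if $A$ can be cut into finitely many pieces which, suitably translated, partition $B$. Laczkovich \cite{L90} solved Tarski's circle squaring problem by proving that a disk and a square of equal area are related in this way. His pieces came from the axiom of choice. Measurable pieces were found by Grabowski, M\'ath\'e and Pikhurko \cite{GMP}, and Borel pieces by Marks and Unger \cite{MU}. M\'ath\'e, Noel and Pikhurko \cite{MNP} obtained Jordan measurable pieces which are Boolean combinations of $F_\sigma$ sets. (Boolean combinations are always finite.) Most recently, Unger, Varadarajan and Weilacher \cite{UVW} reached the class $\boldDelta^0_2$ of sets that are both $F_\sigma$ and $G_\delta$.

Our purpose is to give an elementary proof of their theorem. The proof also yields the following sharper statement, which answers \cite[Question 1.2]{UVW}.

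\begin{theorem}\label{thm:circle}
A closed disk and a closed square of equal area are equidecomposable by translations with pieces that are Boolean combinations of open sets.
\end{theorem}

As in all work on the subject since \cite{L92}, the natural hypothesis is a bound on the size of the boundaries.

\begin{definition}
The \emph{upper Minkowski dimension} $\mink(X)$ of a bounded set $X\subseteq\R^k$ is the infimum of the $s\geq0$ such that $X$ can be covered by $O(\delta^{-s})$ cubes of side $\delta$ for all $0<\delta\leq 1$.
\end{definition}

\begin{theorem}\label{thm:main}
Suppose $A,B\subseteq\R^k$ are bounded, have the same positive Lebesgue measure, and satisfy $\mink(\partial A),\mink(\partial B)<k$. Then there is an equidecomposition of $A$ and $B$ by translations with the following properties.
\begin{enumerate}
\item Each piece is a countable union of Boolean combinations of open sets and translates of $A$ and $B$. If $A,B\in\boldDelta^0_\alpha$ with $\alpha\geq2$, then each piece is in $\boldDelta^0_\alpha$.
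\item Each piece is Jordan measurable.
\item If $A$ and $B$ are semialgebraic, then each piece is a Boolean combination of open sets.
\end{enumerate}
\end{theorem}

Part (1) is the main theorem of \cite{UVW} (Theorem 1.4 there), and part (3) contains Theorem \ref{thm:circle}. The only outside result we quote is a standard fact about semialgebraic sets, and it is needed only for (3).

\subsection{Rounding by self-similarity}

We keep the three-step plan of Marks and Unger \cite{MU}: find a bounded real flow from $A$ to $B$, round it to an integral flow, and read off a bijection. The difficult step is the second. In \cite{MU,MNP,UVW}, and in the shorter rounding algorithm of Bowen, Kun and Sabok \cite{BKS}, it is carried out along a \emph{toast}, an exhaustion of the orbits by nested finite sets. The toast of \cite{UVW} is built, following Gao, Jackson, Krohne and Seward \cite{GJKS}, by way of asymptotic dimension, rainbow toasts and bounded geometry decompositions. It is then combined with the rounding algorithm of \cite{MNP} and with Laczkovich's discrepancy estimates for random translations.

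We avoid all of this by choosing the translations differently. Given $d\geq 8$, let $\theta\in(1/3,1/2)$ be the solution of $2\theta+\theta^d=1$, so that
\begin{equation}\label{eq:relation}
\theta^n=2\theta^{n+1}+\theta^{n+d}\qquad(n\geq0).
\end{equation}
Let $G$ be the graph on $\R^k$ joining $x$ to $x+\theta^je_i$ for $0\leq j<d$ and $1\leq i\leq k$. Our rounding theorem is as follows; the terminology is explained in Section \ref{sec:prelim}.

\begin{theorem}\label{thm:round}
Let $f:\R^k\to\Z$ and let $\phi$ be a periodic tame $f$-flow on $G$. Then there is a periodic integral $f$-flow $\psi$ on $G$ which is $\cB$-simple on every box and satisfies $\|\psi\|\leq C(1+\|\phi\|)$, where $C$ depends only on $k$ and $d$.
\end{theorem}

The proof uses \eqref{eq:relation} twice. First, a step of length $\theta^n$ is congruent modulo $\theta^{n+1}$ to a step of length $\theta^{n+d}$. This lets us pass rounding errors down to smaller and smaller cubes, as the Euclidean algorithm does with remainders. We get an integral flow, but one that uses steps of all the lengths $\theta^n$. Second, a step of length $\theta^{n+d}$ can be replaced by three much longer steps. Iterating this turns the steps we have used into edge-disjoint walks in $G$.

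Several ingredients are adapted from earlier work. Building a real flow by telescoping averages is an idea of \cite{MU}, although here a Riemann sum takes the place of the discrepancy estimate. The passage from an integral flow to a bijection is also from \cite{MU}, with cosets of $\Z^k$ in place of their tiles. Rounding finite approximations of the real flow in order to save complexity is an idea of \cite{MNP}. Algebraic translations were used by Marks and Unger \cite{MUnew} in an elementary proof of Laczkovich's original, nonconstructive, theorem. Finally, our walks accumulate only on a nowhere dense set, a phenomenon familiar from Katznelson's $\alpha\beta$-sets \cite{Kat}. We do not recover the results of \cite{UVW} about toasts themselves.

\subsection{Outline of the paper}

Section \ref{sec:prelim} fixes notation and deduces Theorem \ref{thm:main} from Theorem \ref{thm:round}. Sections \ref{sec:rounding} and \ref{sec:routing} contain the two halves of the proof of Theorem \ref{thm:round}.

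\section{Preliminaries}\label{sec:prelim}

Fix $A$ and $B$ as in Theorem \ref{thm:main}. Choose $0<\varepsilon<1$ so that both boundaries have upper Minkowski dimension less than $k-\varepsilon$. Then choose $d\geq8$ so that
\[
\kappa:=3^{1/(d-1)}<2^{\varepsilon},
\]
and let $\theta$ be as above. We write $\lambda$ for Lebesgue measure and $\|\cdot\|$ for the supremum norm. \emph{Periodic} means invariant under $\Z^k$, and a function is \emph{supported in} $X$ if it vanishes off $X$.

\subsection{The graph}

An \emph{edge of level $n\geq0$} is a triple $(x,n,i)$ with $x\in\R^k$ and $1\leq i\leq k$. It runs from $x$ to $x+\theta^ne_i$. Thus $G$ consists of the edges of level less than $d$, and each point lies on $2kd$ of them.

A \emph{field} is a function $g:\R^k\to\R^k$. It is \emph{integral} if its values lie in $\Z^k$. If each edge $(x,n,i)$ of level $n$ carries the amount $g(x)_i$, then the net amount leaving $x$ is
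\[
\dv_n g(x)=\sum_{i=1}^k\bigl(g(x)_i-g(x-\theta^ne_i)_i\bigr).
\]
An \emph{$f$-flow on $G$} is a tuple of fields $\phi=(\phi_0,\dots,\phi_{d-1})$ with $\sum_{j<d}\dv_j\phi_j=f$. Properties of functions are applied to fields and flows coordinatewise.

\subsection{Some classes of sets and functions}

A \emph{box} is a product of bounded intervals. Let $\cA$ be the algebra of sets generated by the boxes and the translates of $A$ and $B$.

\begin{definition}
A function is \emph{$\cA$-simple} if it takes finitely many values, each on a set in $\cA$, and likewise for other algebras. A bounded function is \emph{tame} if on every box it is a uniform limit of $\cA$-simple functions.
\end{definition}

Tame functions are closed under translation, linear combinations, multiplication by indicators of boxes, and uniform limits. A tame function $h$ with bounded support can be split as
\begin{equation}\label{eq:split}
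h=z+r,\qquad z\text{ integer valued and $\cA$-simple},\qquad\|r\|<1.
\end{equation}
Indeed, take an $\cA$-simple $h'$ with $\|h-h'\|<1/2$ and round it to a nearest integer. Necessarily $z=h$ wherever $h$ is an integer. So $z$ and $r$ vanish wherever $h$ does, and if $h$ is integer valued then it is $\cA$-simple.

\begin{definition}
A set $E\subseteq\R^k$ is \emph{good} if there is a closed null set $K$, disjoint from $E$, such that every point outside $K$ lies in an open box $U$ with $E\cap U\in\cA$. Let $\cB$ be the algebra generated by the good sets.
\end{definition}

The algebra $\cB$ is translation invariant and contains $\cA$. Our pieces will belong to it, which is enough by the next lemma.

\begin{lemma}\label{lem:complexity}
Every bounded set in $\cB$ has the properties required of the pieces in (1)--(3) of Theorem \ref{thm:main}.
\end{lemma}

\begin{proof}
Let $E$ be good, as witnessed by $K$. Write $\R^k\setminus K$ as a countable union of open boxes $U_n$ with $E\cap U_n\in\cA$.

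(1) Both $E=\bigcup_n(E\cap U_n)$ and its complement $K\cup\bigcup_n(U_n\setminus E)$ are countable unions of the required kind. Such unions are closed under finite unions and intersections, so they include all of $\cB$. If $A,B\in\boldDelta^0_\alpha$ with $\alpha\geq 2$, this gives $\cB\subseteq\boldSigma^0_\alpha$, and so $\cB\subseteq\boldDelta^0_\alpha$ by taking complements.

(2) The sets with null boundary form an algebra containing $\cA$. It contains $E$ because $\partial E\subseteq K\cup\bigcup_n\partial(E\cap U_n)$.

(3) Now the sets in $\cA$ are semialgebraic. For any set $X$ put $X^{(0)}=X$ and $X^{(j+1)}=\overline{X^{(j)}}\setminus X^{(j)}$. If $X$ is nonempty and semialgebraic, then $X^{(1)}$ is semialgebraic of smaller dimension \cite[Proposition 2.8.13]{BCR}, so $X^{(k+1)}=\emptyset$. For open $U$, the set $X^{(j)}\cap U$ depends only on $X\cap U$. Hence $E^{(k+1)}\subseteq K$. Since $E^{(j)}=\overline{E^{(j)}}\setminus E^{(j+1)}$, the set $E=E\setminus K$ is a Boolean combination of the closed sets $K,\overline{E^{(0)}},\dots,\overline{E^{(k)}}$.
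\end{proof}

\subsection{Flows and equidecompositions}

Theorem \ref{thm:main} is invariant under dilation, so we replace $A,B$ by $RA,RB$, where $R\geq1$ will be chosen at the end. The algebras $\cA$ and $\cB$ now refer to the dilated sets. Put $M=R^{k-\varepsilon}$. In this subsection implied constants depend only on $k,d,\varepsilon$ and the original sets. Thus $\lambda(A)=\lambda(B)$ is a fixed positive multiple of $R^k$, and $\partial A\cup\partial B$ meets $O(M\delta^{\varepsilon-k})$ cubes of any grid of mesh $\delta\leq1$. Define periodic tame functions
\[
a(x)=|A\cap(x+\Z^k)|,\qquad b(x)=|B\cap(x+\Z^k)|.
\]

\begin{lemma}\label{lem:real}
We have $\|a-\lambda(A)\|=O(M)$, and there is a periodic tame $(a-b)$-flow $\phi$ on $G$ with $\|\phi\|=O(M)$.
\end{lemma}

\begin{proof}
The \emph{word length} of a vector is the least number of terms $\pm\theta^je_i$, with $j<d$, that sum to it. By \eqref{eq:relation} and induction, $\theta^ne_i$ has word length at most $\kappa^n$, because $\kappa^n+2\kappa^{n+1}\leq3\kappa^{n+1}=\kappa^{n+d}$.

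Since $\theta>1/3$, the greedy algorithm gives for each $t\in[0,1)$ digits $c_j\in\{0,1,2\}$ with $0\leq t-\sum_{j=1}^nc_j\theta^j<\theta^n\leq2^{-n}$. Approximate in this way every coordinate of every point of $2^{-n}\Z^k\cap[0,1)^k$. We obtain a set $F_n$ of $2^{kn}$ vectors of word length $O(\kappa^n)$, such that $F_n+\Z^k$ has exactly one point in each half-open cube of a grid of mesh $2^{-n}$. Here $F_0=\{0\}$.

Let $T_nh(x)$ be the average of $h(x+\gamma)$ over $\gamma\in F_n$. Then
\[
T_na(x)=2^{-kn}\,|A\cap(x+F_n+\Z^k)|
\]
is a Riemann sum for $\lambda(A)$, and only cubes meeting $\partial A$ contribute to the error. So $\|T_na-\lambda(A)\|=O(M2^{-\varepsilon n})$, and similarly for $b$. The case $n=0$ is the first assertion.

Put $h_n=T_0T_1\cdots T_n(a-b)$, so that $h_0=a-b$. Averaging does not increase the norm, so $\|h_n\|=O(M2^{-\varepsilon n})$. The operators commute, so $h_n-h_{n+1}$ is the average over $\gamma\in F_{n+1}$ of the functions $h_n(x)-h_n(x+\gamma)$. If $\gamma$ has word length $\ell$, this function telescopes into $\ell$ terms of the form $\pm(h(x)-h(x-\theta^je_i))$, where $j<d$ and $h$ is a translate of $h_n$. Each such term equals $\dv_j(\pm he_i)$. Hence there is a periodic tame $(h_n-h_{n+1})$-flow on $G$ of norm $O(M\kappa^n2^{-\varepsilon n})$. As $\kappa<2^\varepsilon$, these flows sum uniformly to the desired $\phi$.
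\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} from Theorem \ref{thm:round}]
Lemma \ref{lem:real} and Theorem \ref{thm:round} give a periodic integral $(a-b)$-flow $\psi$ of norm $O(M)$ which is $\cB$-simple on every box. Let $S$ consist of $0$ and the vectors $\pm\theta^je_i$ with $j<d$. For $s=\theta^je_i$ put
\[
t_s(x)=\max(\psi_j(x)_i,0),\qquad t_{-s}(x)=\max(-\psi_j(x-s)_i,0),
\]
and let $t_0=a-\sum_{s\in S\setminus\{0\}}t_s$. Then $t_0\geq\lambda(A)-O(R^{k-\varepsilon})$, so we can fix $R$ large enough that $t_0\geq0$. The $t_s$ are now periodic functions with nonnegative integer values, and the flow equation gives
\[
\sum_{s\in S}t_s(x)=a(x),\qquad\sum_{s\in S}t_s(x-s)=b(x).
\]

Fix an ordering of $S$, and order $\R^k$ lexicographically. For each coset $x+\Z^k$, cut $A\cap(x+\Z^k)$ into consecutive blocks indexed by $s\in S$, of sizes $t_s(x)$. Likewise cut $B\cap(x+\Z^k)$ into blocks of sizes $t_s(x-s)$. Block $s$ of $A\cap(x+\Z^k)$ and block $s$ of $B\cap(x+s+\Z^k)$ have the same size, and we match them in increasing order. This defines a bijection $\sigma:A\to B$.

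The displacement $\sigma(x)-x$ lies in the finite set $D$ of vectors in $S+\Z^k$ of length at most $\operatorname{diam}(A\cup B)$. For $x\in A$, it is determined by the finitely many numbers $\Char_A(x+v)$, $\Char_B(x+v)$ and $t_s(x+v')$, where $v\in D$, $s\in S$ and $v'\in S-S$. These are $\cB$-simple functions of $x$ on a box containing $A$. So the pieces $\{x\in A\mid\sigma(x)=x+v\}$, for $v\in D$, belong to $\cB$, and Lemma \ref{lem:complexity} applies.
\end{proof}

\section{The rounding algorithm}\label{sec:rounding}

In this section we round a flow using edges of every level. Those of level $n$ will start in the second of the cubes
\[
Q_n=\theta^n[1,2)^k,\qquad W_n=\theta^n[1,12)^k.
\]
No point lies in infinitely many $W_n$. Also $\theta^n[1,4)^k\subseteq W_{n+1}$, since $\theta>1/3$.

For a function or field $h$ with bounded support, define its \emph{folding} onto $Q_n$ by
\[
P_nh(x)=\Char_{Q_n}(x)\sum_{m\in\Z^k}h(x+\theta^nm).
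\]
Folding preserves tameness and integrality. The folding of a translate $h(\cdot-v)$ depends only on $P_nh$ and on $v$ modulo $\theta^n\Z^k$. Together with \eqref{eq:relation}, this gives
\begin{equation}\label{eq:fold}
\begin{gathered}
P_n\dv_jg=P_n\dv_jP_ng,\qquad P_n\dv_ng=0,\\
P_{n+1}\dv_ng=P_{n+1}\dv_{n+d}g
\end{gathered}
\end{equation}
for all $n,j$ and every field $g$ with bounded support.

\begin{lemma}\label{lem:fold}
Let $c\in\{2,\dots,12\}$ and let $h$ be a tame function supported in $\theta^n[1,c)^k$. There is a tame field $H_nh$, supported in the same cube and integral if $h$ is integer valued, such that
\[
h-P_nh=\dv_nH_nh\qquad\text{and}\qquad\|P_nh\|,\|H_nh\|\leq11^k\|h\|.
\]
\end{lemma}

\begin{proof}
The cube is the disjoint union of the at most $11^k$ cells $Q_n+\theta^nm$ with $m\in\{0,\dots,c-2\}^k$. For $x$ in the cell $Q_n+\theta^nm$, send the amount $h(x)$ from $x$ to $x-\theta^nm$ along edges of level $n$, lowering the first coordinate, then the second, and so on. Let $H_nh$ record the total signed amount on each edge. Each cell contributes at most once to a given edge. Each coordinate of $H_nh$ is a finite sum of translates of the functions $-h\Char_{Q_n+\theta^nm}$, so it is tame.
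\end{proof}

\begin{lemma}\label{lem:scales}
Let $f$ and $\phi$ be as in Theorem \ref{thm:round}. There are integral $\cA$-simple fields $\eta_n$, supported in $W_n$, such that
\[
\Char_{Q_0}f=\sum_{n\geq0}\dv_n\eta_n
\]
pointwise and $\sup_n\|\eta_n\|\leq C'(1+\|\phi\|)$, where $C'$ depends only on $k$ and $d$.
\end{lemma}

\begin{proof}
By induction on $n$ we define tame fields $g_{n,j}$ for $n<j<n+d$, supported in $Q_n$. Writing
\[
u_n=\sum_{n<j<n+d}\dv_jg_{n,j},\qquad f_n=P_nu_n,
\]
we will ensure that $f_n$ is integer valued. Start with $g_{0,j}=\Char_{Q_0}\phi_j$. Since $\phi$ is periodic, $\dv_0\phi_0=0$ and $f_0=\Char_{Q_0}f$.

Suppose the $g_{n,j}$ are given. Then $u_n$ is supported in $\theta^n[1,3)^k$. By \eqref{eq:split} we can write $-H_nu_n=z_n+r_n$, where both fields are tame and supported in that cube, $z_n$ is integral, and $\|r_n\|<1$. As $f_n=u_n-\dv_nH_nu_n$, we have
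\begin{equation}\label{eq:w}
w_n:=f_n-\dv_nz_n=u_n+\dv_nr_n.
\end{equation}
The first expression shows that $w_n$ is integer valued and supported in $\theta^n[1,4)^k\subseteq W_{n+1}$. Now set
\[
g_{n+1,j}=P_{n+1}g_{n,j}\quad(n+1<j<n+d),\qquad g_{n+1,n+d}=P_{n+1}r_n.
\]
Apply $P_{n+1}$ to the second expression in \eqref{eq:w}. By \eqref{eq:fold}, the term $j=n+1$ of $u_n$ disappears, $\dv_nr_n$ may be replaced by $\dv_{n+d}r_n$, and each field may be replaced by its folding. Therefore
\[
P_{n+1}w_n=P_{n+1}u_{n+1}=f_{n+1}.
\]
In particular $f_{n+1}$ is integer valued, and the induction continues.

Let $\eta_0=z_0$ and $\eta_n=z_n+H_nw_{n-1}$ for $n\geq1$. These fields are integral, tame and supported in $W_n$, hence $\cA$-simple. We have $\dv_0\eta_0=f_0-w_0$, and for $n\geq1$,
\[
\dv_n\eta_n=(f_n-w_n)+(w_{n-1}-f_n)=w_{n-1}-w_n.
\]
At any given point $w_n$ is eventually zero, so these terms sum to $f_0$.

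It remains to see that the norms do not grow with $n$. Each $g_{n,j}$ arises by fewer than $d$ foldings from $g_{0,j}$ (if $j<d$) or from $r_{j-d}$ (if $j\geq d$). So $\|g_{n,j}\|\leq11^{kd}(1+\|\phi\|)$ by Lemma \ref{lem:fold}. The same lemma and the bound $\|\dv_jg\|\leq2k\|g\|$ now show in turn that $u_n$, $f_n$, $z_n$, $w_n$ and $\eta_n$ have norm at most $1+\|\phi\|$ times a constant depending only on $k$ and $d$.
\end{proof}

\section{Construction of a flow on $G$}\label{sec:routing}

We now remove the edges of level $d$ and above, at no cost in the norm.

\begin{lemma}\label{lem:route}
Let $\eta_n$, for $n\geq0$, be uniformly bounded integral $\cA$-simple fields with $\eta_n$ supported in $W_n$. Then there is an integral $\cB$-simple $(\sum_n\dv_n\eta_n)$-flow $\xi$ on $G$, supported in $[-12,12]^k$, with $\|\xi\|\leq\sup_n\|\eta_n\|$.
\end{lemma}

\begin{proof}
Call an edge $(x,n,i)$ \emph{central} if $x\in\theta^n[-12,12]^k$, and a \emph{root} if $x\in W_n$. A central edge $(x,n+d,i)$, where $n\geq0$, is the \emph{parent} of three \emph{children}:
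\[
(x-\theta^{n+1}e_i,\ n+1,\ i),\qquad(x-\theta^{n+1}e_i,\ n,\ i),\qquad(x+\theta^{n+d}e_i,\ n+1,\ i).
\]
Traverse the first backwards, the second forwards and the third backwards. By \eqref{eq:relation}, this is the walk
\[
x\ \to\ x-\theta^{n+1}e_i\ \to\ x+(\theta^{n+1}+\theta^{n+d})e_i\ \to\ x+\theta^{n+d}e_i,
\]
which has the same start and end as the parent.

\begin{claim}\label{claim:forest}
Every child is central and is not a root. It has only one parent, and occurs only once among that parent's children.
\end{claim}

\begin{proof}
If $(y,l,i)$ is a first, second or third child, then $\theta^{-l}y$ is within $13\theta^{d-1}$ of $-e_i$, $-\theta e_i$ or $0$ respectively, in the supremum norm. We have $13\theta^{d-1}<13/128<1/6$. So $\|\theta^{-l}y\|<2$ and $\theta^{-l}y_i<1$, which gives the first sentence. The three points $-e_i$, $-\theta e_i$, $0$ are more than $1/3$ apart. So the child determines which of the three formulas produced it, and that formula determines the parent.
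\end{proof}

Starting from a root, repeatedly replace each edge of level at least $d$ by the walk through its children, reversed if the edge is traversed backwards. Levels decrease, so we end with a finite walk in $G$ from the start of the root to its end. By Claim \ref{claim:forest}, an edge of $G$ has a unique chain of ancestors, and a root can occur only at the top of this chain. Hence \emph{each edge of $G$ is used at most once by all of these walks together}.

Define $\xi$ by sending the amount $\eta_n(x)_i$ along the walk of each root $(x,n,i)$, and putting $0$ on unused edges. Then $\xi$ is integral and has the stated norm and support. Only finitely many walks visit a given point, since $G$ has finite degree. Each contributes the same net outflow there as its root. So $\sum_{j<d}\dv_j\xi_j=\sum_n\dv_n\eta_n$.

To see that $\xi$ is $\cB$-simple, fix $j<d$ and $i$, and put $h(x)=\xi_j(x)_i$. For $r\geq1$ let $K_r$ be the set of $x$ such that $(x,j,i)$ has at least $r$ generations of ancestors. Prescribing which kind of child occurs in each generation fixes the level $n\geq(d-1)r$ of the $r$-th ancestor. The corresponding points $x$, if any, form a translate of $\theta^n[-12,12]^k$. So $K_r$ is a union of at most $3^r$ closed cubes of side at most $24\theta^{(d-1)r}$. As $3\theta^{d-1}<1$, the closed set $K=\bigcap_rK_r$ is null.

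For $x\in K$ the chain of ancestors has no top, so $h(x)=0$. Off $K_r$, only roots fewer than $r$ generations up contribute to $h$. So on this open set $h$ agrees with a finite sum of translates of the functions $\pm\eta_n(\cdot)_i$, and such a sum is $\cA$-simple. Thus $K$ witnesses that $h^{-1}(m)$ is good for every $m\neq0$. Since $h$ takes finitely many values, it is $\cB$-simple.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem \ref{thm:round}]
Lemmas \ref{lem:scales} and \ref{lem:route} give an integral $\cB$-simple $(\Char_{Q_0}f)$-flow $\xi$ on $G$, supported in $[-12,12]^k$, with $\|\xi\|\leq C'(1+\|\phi\|)$. Put
\[
\psi_j(x)=\sum_{m\in\Z^k}\xi_j(x+m)\qquad(j<d).
\]
Since $f$ is periodic and the integer translates of $Q_0$ partition $\R^k$, this is a periodic integral $f$-flow. At each point at most $25^k$ terms are nonzero, so $\|\psi\|\leq25^kC'(1+\|\phi\|)$. On each box only finitely many terms are nonzero, so $\psi$ is $\cB$-simple there.
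\end{proof}

\end{document}
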